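# The subspace flatness conjecture and a linear flatness theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp upper bound for the covering radius of a convex body in terms of the volumes of its lattice projections. It proves the subspace flatness conjecture of Kannan, Lovász and Dadush, with the exact constant $1+\frac12+\dots+\frac1n$. It also shows that Khinchine's flatness constant is linear in the dimension, and it improves Chebotarev's bound for products of inhomogeneous linear forms from $2^{-n/2}$ to $e^{-n/2}$.

## 1. Results

Let $K\subset\mathbb R^n$ be a convex body, not necessarily symmetric, and let $\Lambda$ be a lattice of full rank. The covering radius and the lattice width are
$$\mu(K,\Lambda)=\min\{t>0:\Lambda+tK=\mathbb R^n\},\qquad \operatorname{lw}(K,\Lambda)=\min_{0\ne y\in\Lambda^*}\ \max_{x,x'\in K}\langle y,x-x'\rangle .$$
Write $|L$ for orthogonal projection onto a subspace $L$. For $1\le d\le n$ put
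$$p_d(K,\Lambda)=\inf_L\frac{\operatorname{vol}_d(K|L)}{\det(\Lambda|L)},$$
where $L$ runs over the $d$-dimensional subspaces spanned by vectors of $\Lambda^*$. A covering projects to a covering, so
$$\mu(K,\Lambda)\ \ge\ \mu_{KL}(K,\Lambda):=\max_d\,p_d(K,\Lambda)^{-1/d}.$$
Let $H_n=\sum_{j=1}^n1/j$.

### Previous results

**Subspace flatness.** Let $C_{KL}(n)$ be the supremum of $\mu/\mu_{KL}$ in dimension $n$. Kannan and Lovász [KL] proved $H_n\le C_{KL}(n)\le n$. The subspace flatness conjecture [Dad] asserts that $C_{KL}(n)=O(\log n)$. Reis and Rothvoss [RR] obtained $O(\log^3n)$. The best previous bound is $O(\log^{3/2}n)$, due to Letwin, Reis and Rothvoss [LRR].

**Flatness.** Let $\operatorname{Flt}(n)$ be the supremum of the lattice widths of convex bodies with no interior lattice point. It is conjectured to be $O(n)$ [BLPS]. Known upper bounds include $O(n^2)$ [KL], $O(n^{3/2})$ [BLPS], $O(n\log^2n)$ [RR] and Bizeul's $O(n\log n)$ (see [LRR]). The best previous bound is $O(n\sqrt{\log n})$ [LRR]. Mayrhofer, Schade and Weltge [MSW] proved $\operatorname{Flt}(n)\ge2n-O(\sqrt n)$ and asked whether $2n$ can be exceeded.

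**Products of linear forms.** Minkowski's conjecture asserts that every translate of a lattice of determinant $1$ contains a point with $|x_1\cdots x_n|\le2^{-n}$. Chebotarev proved this with $2^{-n/2}$ in 1934. For large $n$, the best refinement we know is Malyshev's $2^{-n/2}\cdot O(\sqrt{(\log n)/n})$ [Mal].

### New results

**Theorem 1.** *Let $a_1,\dots,a_n>0$ satisfy*
$$d!\,p_d(K,\Lambda)\ \ge\ a_1a_2\cdots a_d\qquad(1\le d\le n).\tag{1}$$
*Then*
$$\mu(K,\Lambda)\ \le\ \frac1{a_1}+\dots+\frac1{a_n}.$$
*For every sequence $a_1\le\dots\le a_n$, equality is attained by a simplex.*

**Corollary 2.** *For every $n$, $C_{KL}(n)=H_n$. In particular, the subspace flatness conjecture holds.*

Let $\kappa>0$ be any constant such that
$$\operatorname{vol}(C)\operatorname{vol}(C^\circ)\ge\kappa^d/d!\tag{2}$$
for all $d$ and all origin-symmetric convex bodies $C\subset\mathbb R^d$. Kuperberg [Kup] proved (2) with $\kappa=\pi$.

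**Corollary 3.** *For every $K$ and $\Lambda$,*
$$\mu(K,\Lambda)\operatorname{lw}(K,\Lambda)\le\frac4\kappa\,(2n-H_n).$$
*If $K$ is centrally symmetric, the bound improves to $4n/\kappa$. In particular, $\operatorname{Flt}(n)<8n/\pi$.*

The symmetric Mahler conjecture is (2) with $\kappa=4$; a proof is given in the recent preprint [OAI1]. With that value, Corollary 3 and [MSW] give
$$2n-O(\sqrt n)\ \le\ \operatorname{Flt}(n)\ \le\ 2n-H_n ,$$
which answers the question of [MSW]. The flatness constant of centrally symmetric bodies is then exactly $n$, attained for $\mathbb Z^n$ by $\{x:\sum|x_j-\frac12|\le\frac n2\}$. Only these two refinements depend on [OAI1].

**Corollary 4.** *Every translate of a lattice of determinant $1$ in $\mathbb R^n$ contains a point with $|x_1\cdots x_n|\le e^{-n/2}$.*

This is an exponential improvement on Chebotarev's bound, but it does not reach Minkowski's conjectured value.

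### Method and credits

Our starting point is Henk's work on free planes in sphere packings [Hen]. Building on [KL], he bounds the $d$-th covering minimum from below by $p_d^{-1/d}$. He then estimates $p_d$, one dimension at a time, through the duality $(\Lambda|L)^*=\Lambda^*\cap L$. We use this scheme in the opposite direction. If $\Lambda^*$ has no dense sublattices, the same duality makes every $p_d$ large. Theorem 1 turns this information into a covering.

To prove Theorem 1, we regard lattice points as monomials on $(\mathbb C^*)^n$. The number $p_d$ bounds from below the number of independent Laurent polynomials of given degree on every $d$-dimensional subvariety. We use these polynomials to build a plurisubharmonic weight of slow growth with an isolated non-integrable point. Hörmander's theorem then produces a lattice point.

Several ideas are borrowed. Ambro and Ito [AI] linked flatness to adjoint linear systems. Cutting down singular loci comes from work on Fujita's conjecture [AS, Hel]; the recent linear bounds for that problem [Han, OAI2] motivated our approach, but are not used. Products over a basis come from Fujita and Odaka [FO], and the use of bases adapted to two filtrations from Abban and Zhuang [AZ]. The $L^2$ argument follows Bombieri [Bom].

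## 2. Sharpness and the corollaries

If $K$ has no interior lattice point, then $\mu(K,\Lambda)\ge1$. Indeed, every translate of $\mu K$ contains a lattice point, and for $\mu<1$ some translate of $\mu K$ lies in the interior of $K$.

For $\Lambda=\mathbb Z^n$, the number $p_d$ is the infimum of $\operatorname{vol}_d(PK)$ over linear maps $P:\mathbb R^n\to\mathbb R^d$ with $P\mathbb Z^n=\mathbb Z^d$.

**Sharpness in Theorem 1.** Let $a_1\le\dots\le a_n$, $K=\operatorname{conv}(0,a_1e_1,\dots,a_ne_n)$ and $\Lambda=\mathbb Z^n$. For each $P$, some $d$ of the integer vectors $Pe_j$ are linearly independent. Hence $d!\operatorname{vol}(PK)\ge a_1\cdots a_d$. For $t=\sum1/a_j$, the simplex $tK$ has no interior lattice point, so $\mu\ge t$.

**Proof of Corollary 2.** Apply Theorem 1 with $a_j=j/\mu_{KL}$ to get $\mu\le H_n\,\mu_{KL}$. The simplex above with $a_j=j$, which is the example of [KL], gives equality. ∎

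**Proof of Corollary 3.** Let $\ell=\operatorname{lw}(K,\Lambda)$. Take $L$ as in the definition of $p_d$, and put $C=(K-K)|L$. Every nonzero $y\in\Lambda^*\cap L$ has $\max_{x\in C}\langle x,y\rangle\ge\ell$. Minkowski's first theorem in $L$ therefore gives
$$\ell^d\operatorname{vol}_d(C^\circ)\le2^d\det(\Lambda^*\cap L)=\frac{2^d}{\det(\Lambda|L)}.$$
By (2),
$$d!\operatorname{vol}_d(C)\ge(\kappa\ell/2)^d\det(\Lambda|L).$$
The Rogers–Shephard inequality [RS] states that $\operatorname{vol}_d(C)\le\binom{2d}d\operatorname{vol}_d(K|L)$. Since $\binom{2d}d=\prod_{j\le d}(4-2/j)$, condition (1) holds with
$$\frac1{a_j}=\frac4{\kappa\ell}\Big(2-\frac1j\Big).$$
If $K$ is symmetric, then $\operatorname{vol}_d(C)=2^d\operatorname{vol}_d(K|L)$, and (1) holds with $1/a_j=4/(\kappa\ell)$. Apply Theorem 1. ∎

**Proof of Corollary 4.** A lattice of determinant $1$ is *stable* if all its sublattices, of every rank, have determinant at least $1$. By Solan [Sol, Theorem 1.2], which extends work of Shapira and Weiss, every lattice of determinant $1$ is mapped to a stable one by a positive diagonal matrix of determinant $1$. Such matrices preserve $x_1\cdots x_n$, so we may assume that $\Lambda$ is stable. Then $\det(\Lambda|L)=1/\det(\Lambda\cap L^\perp)\le1$.

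Let $K=\{x:\sum|x_i|\le1\}$. Write $e_i|L=\sqrt{c_i}\,u_i$ with unit vectors $u_i$, omitting indices with $c_i=0$. Then $\sum c_i\,u_i\otimes u_i=\mathrm{Id}_L$ and $\sum c_i=d$. In this situation Barthe's inequality [Bar] states that, for integrable $f_i\ge0$,
$$\int_L\sup\Big\{\prod f_i(s_i)^{c_i}:x=\sum c_is_iu_i\Big\}\,dx\ \ge\ \prod\Big(\int_{\mathbb R}f_i\Big)^{c_i}.$$
For $f_i(s)=e^{-|s|/\sqrt{c_i}}$, the integrand on the left is $e^{-\|x\|_{K|L}}$. Using also the convexity of $c\log c$, we get
$$d!\operatorname{vol}_d(K|L)\ge2^d\prod c_i^{c_i/2}\ge2^d(d/n)^{d/2}.$$
Thus (1) holds with $a_j=2\exp\big(\frac12\int_{j-1}^j\log(es/n)\,ds\big)$. Theorem 1 and Jensen's inequality give
$$\mu(K,\Lambda)\le\frac12\int_0^n\sqrt{\frac n{es}}\,ds=\frac n{\sqrt e}.$$
So every translate of $\Lambda$ contains a point with $\frac1n\sum|x_i|\le e^{-1/2}$. Apply the AM–GM inequality. ∎

## 3. Tools

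From now on $\Lambda=\mathbb Z^n$, $0\in\operatorname{int}K$, and (1) holds. Decreasing the $a_j$ preserves (1), so we may assume they are rational.

Let $\|\cdot\|_K$ be the gauge of $K$ and $h_K$ its support function. Put $T=(\mathbb C^*)^n$ and $R=\mathbb C[x_1^{\pm1},\dots,x_n^{\pm1}]$. For nonzero $f=\sum c_ux^u\in R$, define
$$\deg f=\max\{\|u\|_K:c_u\ne0\}.$$
Then $\deg(fg)\le\deg f+\deg g$.

### Singularities

We use the standard theory in [Laz, Chapter 9]. A *divisorial valuation* is $v=c\cdot\operatorname{ord}_E$, where $c>0$ and $E$ is a prime divisor on a smooth variety $Y$ with a birational morphism $Y\to T$. Its *centre* is the closure of the image of $E$ in $T$. Its *log discrepancy* is
$$A(v)=c\,(1+\operatorname{ord}_EK_{Y/T})>0,$$
where $K_{Y/T}$ is the relative canonical divisor. The letter $v$ always denotes such a valuation. For an ideal $I$, put $v(I)=\min_{f\in I}v(f)$, with $v(0)=\infty$. Thus $v(I)>0$ exactly when $I$ vanishes on the centre of $v$.

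A *$\mathbb Q$-ideal* is a finite formal product $\mathfrak a=\prod\mathfrak a_j^{c_j}$ of nonzero ideals of $R$, with rational $c_j\ge0$. Put $v(\mathfrak a)=\sum c_jv(\mathfrak a_j)$. We say that $\mathfrak a$ has *degree at most $D$* if each $\mathfrak a_j$ is generated by elements of degree at most $D_j$, where $\sum c_jD_j\le D$.

We call $\mathfrak a$ *lc at $z$* if $v(\mathfrak a)\le A(v)$ for all $v$ whose centre contains $z$. We call it *klt at $z$* if these inequalities are all strict. Both conditions can be checked on a log resolution, and both make sense for real exponents. We use three known facts.

**(F1)** [Laz, §§9.2–9.3] The product $\mathfrak a$ is klt at $z$ if and only if its multiplier ideal $\mathcal J(\mathfrak a)$ is trivial at $z$. If the $g_{jl}$ generate $\mathfrak a_j$, this is also equivalent to the integrability of $\prod_j(\sum_l|g_{jl}|^2)^{-c_j}$ near $z$.

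**(F2)** (The summation formula of Mustață and Takagi, in the form of [JM, Corollary 2].) For a $\mathbb Q$-ideal $\mathfrak c$, nonzero ideals $I,I'$ and $\lambda>0$,
$$\mathcal J\big(\mathfrak c\cdot(I'+I)^\lambda\big)=\sum_{0\le\beta\le\lambda}\mathcal J\big(\mathfrak c\cdot (I')^{\lambda-\beta}I^\beta\big).$$

**(F3)** (Hörmander's theorem with singular weights [Dem, Chapter 5].) Let $\omega$ be a Kähler form on a Stein $n$-fold, and let $\varphi$ be plurisubharmonic with $i\partial\bar\partial\varphi\ge\omega$. Every $\bar\partial$-closed $(n,1)$-form in $L^2(e^{-2\varphi})$ is $\bar\partial$ of an $(n,0)$-form in $L^2(e^{-2\varphi})$. The norm on $(n,0)$-forms does not depend on $\omega$.

The first lemma converts an isolated singularity into a covering.

**Lemma 5.** *Suppose that a $\mathbb Q$-ideal $\mathfrak a$ of degree at most $D$ is not klt at a point $z\in T$, but is klt at every other point of a neighbourhood of $z$. Then $\mu(K,\mathbb Z^n)\le D$.*

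*Proof.* Fix $t>D$ and $b\in\mathbb R^n$. It suffices to find a lattice point in $b+tK$.

Write $x_j=e^{\xi_j+i\vartheta_j}$. Choose generators $g_{jl}$ of $\mathfrak a_j$ of degree at most $D_j$, so that $\log|g_{jl}|\le D_jh_K(\xi)+O(1)$. For small $\delta>0$, the function
$$\varphi=\tfrac12\sum_jc_j\log\sum_l|g_{jl}|^2+\langle b,\xi\rangle+\delta\sqrt{1+|\xi|^2}$$
satisfies
$$\varphi\le t\,h_K(\xi)+\langle b,\xi\rangle+O(1)\quad\text{on }T.\tag{3}$$
Its last term has positive definite Hessian in $\xi$. Applying $i\partial\bar\partial$ to that term gives a Kähler form $\omega$ with $i\partial\bar\partial\varphi\ge\omega$.

Let $\chi$ be a smooth function equal to $1$ near $z$, with compact support in the given neighbourhood. Let $\Omega=\bigwedge_jdx_j/x_j$. By (F1), $\bar\partial\chi\wedge\Omega$ lies in $L^2(e^{-2\varphi})$. By (F3), there is a function $\psi$ with
$$\bar\partial\psi=\bar\partial\chi,\qquad\int_T|\psi|^2e^{-2\varphi}\,d\xi\,d\vartheta<\infty.$$
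Near $z$, the function $\psi$ is holomorphic and $e^{-2\varphi}$ is not integrable. Hence $\psi(z)=0$. So $F=\chi-\psi$ is holomorphic on $T$, and $F(z)=1$. By (3) and the compact support of $\chi$,
$$\int_T|F|^2e^{-2th_K(\xi)-2\langle b,\xi\rangle}\,d\xi\,d\vartheta<\infty.$$
Choose $u\in\mathbb Z^n$ such that $x^u$ occurs in the Laurent series of $F$. Parseval's identity in $\vartheta$ gives
$$\int_{\mathbb R^n}e^{2\langle u-b,\xi\rangle-2th_K(\xi)}\,d\xi<\infty.$$
If $u-b\notin tK$, the exponent is positive on a nonempty open cone, which is impossible. Hence $u\in b+tK$. ∎

The next lemma will let us alter a function by elements of the ideal of a subvariety along which we already have a singularity.

**Lemma 6.** *Let $\mathfrak c$ be a $\mathbb Q$-ideal. Let $v'$ be a divisorial valuation with $v'(\mathfrak c)\ge A(v')$, whose centre contains $z$ and has ideal $I$. Let $0\ne f\in R$ and $\lambda\in\mathbb Q_{\ge0}$. If $\mathfrak c\cdot(f)^\lambda$ is not lc at $z$, then $\mathfrak d=\mathfrak c\cdot((f)+I)^\lambda$ is not lc at $z$.*

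*Proof.* We may assume $\lambda>0$. There are $v$ with centre containing $z$, and $0<\eta<\lambda$, such that $v(\mathfrak c)+(\lambda-\eta)v(f)>A(v)$. Since $v'(I)>0$, there is a rational $\theta\in(0,1)$ with
$$\theta\big(v(\mathfrak c)+(\lambda-\eta)v(f)\big)>A(v),\qquad\theta\big(v'(\mathfrak c)+\eta\,v'(I)\big)>A(v').$$
For $0\le\beta\le\lambda$, the product $(\mathfrak c\,(f)^{\lambda-\beta}I^\beta)^\theta$ is not klt at $z$: use $v$ if $\beta\le\eta$, and $v'$ otherwise. By (F1) and (F2), $\mathcal J(\mathfrak d^\theta)$ is a sum of ideals vanishing at $z$. So $\mathfrak d^\theta$ is not klt at $z$. As $\theta<1$, $\mathfrak d$ is not lc at $z$. ∎

We also need the standard finiteness of thresholds in a family.

**Lemma 7.** *Let $U\subset T$ be nonempty and Zariski open, and let $G$ be a variety. Let $\mathfrak b_0,\dots,\mathfrak b_i$ be ideal sheaves on $U\times G$ whose restrictions $\mathfrak b_{j,g}$ to all fibres $U\times\{g\}$ are nonzero. Let $\lambda_j\in\mathbb Q_{\ge0}$ for $j<i$, and suppose that every $\mathfrak a_g=\prod_{j<i}\mathfrak b_{j,g}^{\lambda_j}$ is lc on $U$. Then*
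$$\tau(g)=\inf\Big\{\frac{A(v)-v(\mathfrak a_g)}{v(\mathfrak b_{i,g})}:\ \text{the centre of }v\text{ meets }U,\ \ v(\mathfrak b_{i,g})>0\Big\}\in[0,\infty]$$
*takes finitely many values. Whenever it is finite, the infimum is rational and attained.*

*Proof.* For fixed $g$, the infimum is computed by the finitely many components of the normal crossing divisor on a log resolution. This gives the last assertion.

By Noetherian induction, it remains to show that $\tau$ is constant on some nonempty open subset of an irreducible $G$. We may assume $G$ is smooth. Take a log resolution $Y\to U\times G$ of the $\mathfrak b_j$ that is an isomorphism away from their zeros. By generic smoothness, we can shrink $G$ so that $Y$ and all strata of the normal crossing divisor are smooth and surjective over $G$. Then every $Y_g\to U$ is a log resolution. The orders of the ideals and the discrepancies along its divisors are those on $Y$. Hence $\tau(g)$ does not depend on $g$. ∎

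### Adapted bases

A basis of a finite-dimensional space $V$ is *adapted* to a chain of subspaces if each subspace in the chain is spanned by basis elements. **Any two chains have a common adapted basis**, by the Bruhat decomposition. For $V\subset R$ we use the chains $\{f:\deg f\le s\}$ and $\{f:v(f)\ge s\}$, and speak of bases adapted to the degree or to $v$.

For an ideal $I$ and a basis $B$ of $V$, put
$$\mathfrak b_I(B)=\prod_{f\in B}\big((f)+I\big),\qquad\text{so that}\qquad v(\mathfrak b_I(B))=\sum_{f\in B}\min\{v(f),v(I)\}.$$
For every $s$, a basis adapted to $v$ has at least as many elements with $v(f)\ge s$ as any other basis. Therefore
$$\text{every basis adapted to }v\text{ maximises }B\mapsto v(\mathfrak b_I(B)).\tag{4}$$

## 4. Proof of Theorem 1

Fix $\varepsilon>0$. Give the monomial $y_1^{\alpha_1}\cdots y_r^{\alpha_r}$, with $\alpha_j\in\mathbb Z_{\ge0}$, the *weight* $\sum\alpha_j/a_j$. Let $\sigma_r(N)$ be the least total weight of $N$ distinct monomials in $y_1,\dots,y_r$. The number of monomials of weight at most $s$ is asymptotic to $a_1\cdots a_rs^r/r!$. Hence, as $N\to\infty$,
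$$\sigma_r(N)\sim\frac r{r+1}\,N\Big(\frac{r!\,N}{a_1\cdots a_r}\Big)^{1/r}.\tag{5}$$

### Step 1. Lattice projections control all subvarieties

This is the only step that uses (1).

**Lemma 8.** *Let $Z\subset T$ be an irreducible closed subvariety of dimension $r\ge1$, with ideal $I$. There is a subspace $V\subset R$ of finite dimension $N\ge2$ such that:*

1. *$V\cap I=0$;*
2. *for every basis $B$ of $V$ adapted to the degree, $\mathfrak b_I(B)$ is generated by elements of degree at most $(1+\varepsilon)\sigma_r(N)$.*

*Proof.* Some $r$ of the coordinates $x_j$ form a transcendence basis of $\mathbb C(Z)$. Assign them $\mathbb Q$-linearly independent real values. This defines a monomial valuation, trivial on $\mathbb C$, of the field they generate. Extend it to a real valuation $\nu$ of the finite extension $\mathbb C(Z)$. Its values lie in the $\mathbb Q$-span of the assigned ones.

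The homomorphism $u\mapsto\nu(x^u|_Z)$ on $\mathbb Z^n$ therefore has image isomorphic to $\mathbb Z^r$. It defines a linear map $P:\mathbb R^n\to\mathbb R^r$ with $P\mathbb Z^n=\mathbb Z^r$. Monomials $x^u$ with distinct $Pu$ have distinct valuations, so they are linearly independent modulo $I$.

For each $\gamma\in\mathbb Z^r$, choose $u_\gamma\in\mathbb Z^n\cap P^{-1}(\gamma)$ of least gauge. Each fibre $P^{-1}(\gamma)$ is an integer translate of the rational subspace $\ker P$, so all its points are within a fixed distance of its lattice points. Thus $\|u_\gamma\|_K=\|\gamma\|_{PK}+O(1)$, and
$$N(k):=\#\{\gamma:\|u_\gamma\|_K\le k\}\sim\operatorname{vol}_r(PK)\,k^r\qquad(k\to\infty).$$
Let $V$ be spanned by the corresponding $N=N(k)$ monomials $x^{u_\gamma}$. Then $V\cap I=0$.

Every basis $B$ adapted to the degree has the same multiset of degrees as the monomial basis. So
$$\sum_{f\in B}\deg f=\int_0^k\big(N(k)-N(s)\big)\,ds\sim\frac r{r+1}\,kN.$$
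Let $I$ be generated in degrees at most $k_0$. Then $\mathfrak b_I(B)$ is generated in degrees at most $\sum_{f\in B}(\deg f+k_0)\sim\frac r{r+1}kN$.

By (1), $r!\operatorname{vol}_r(PK)\ge a_1\cdots a_r$. Hence (5) gives $\sigma_r(N)\ge(1-o(1))\frac r{r+1}kN$. Take $k$ large. ∎

### Step 2. A chain of subvarieties ending in a point

We construct irreducible closed subvarieties
$$T=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_m=\{z\},$$
Zariski open sets $T=U_0\supset U_1\supset\dots\supset U_m$, and rational numbers $\lambda_0,\dots,\lambda_{m-1}\ge0$.

Write $I_i$ for the ideal of $Z_i$ and $r_i$ for its dimension. Whenever $r_i\ge1$, choose a space $V_i$ of dimension $N_i$ by Lemma 8. Put
$$\mathfrak b_i(B)=\mathfrak b_{I_i}(B),\qquad S_i(v)=\max_{B\text{ basis of }V_i}v(\mathfrak b_i(B)).$$
We maintain the following properties.

- **(a$_i$)** $U_i$ meets $Z_i$, and $Z_j\cap U_i$ is smooth for all $j\le i$.
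- **(b$_i$)** $\sum_{j<i}\lambda_jS_j(v)\le A(v)$ for every $v$ whose centre meets $U_i$.
- **(c$_i$)** If $i\ge1$, equality holds in (b$_i$) for some valuation $v_i$ with centre $Z_i$.

They hold for $i=0$. Suppose they hold for $i$, and $r_i\ge1$.

Let $G$ be the variety of tuples $g=(B_0,\dots,B_i)$ of ordered bases of $V_0,\dots,V_i$. By (b$_i$), Lemma 7 applies on $U_i$ to the ideals $\mathfrak b_j(B_j)$. Since $N_i\ge2$, some nonzero element of $V_i$ vanishes at a chosen point of $Z_i\cap U_i$. Hence $\tau$ is finite for some $g$. Define
$$\lambda_i=\min_{g\in G}\tau(g).$$
Then $\prod_{j\le i}\mathfrak b_j(B_j)^{\lambda_j}$ is lc on $U_i$ for every choice of bases. So the inequality in (b$_{i+1}$) holds for all centres meeting $U_i$.

Choose $g$ and a valuation $v_{i+1}$ attaining the minimum. Then
$$A(v_{i+1})=\sum_{j\le i}\lambda_j\,v_{i+1}(\mathfrak b_j(B_j))\le\sum_{j\le i}\lambda_jS_j(v_{i+1})\le A(v_{i+1}),$$
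so equality holds throughout.

Let $Z_{i+1}$ be the centre of $v_{i+1}$. It meets $U_i$. Since $v_{i+1}(\mathfrak b_i(B_i))>0$, it lies in $Z_i\cap\{f=0\}$ for some $f\in B_i$. This is a proper subset of $Z_i$, because $V_i\cap I_i=0$. Put $U_{i+1}=U_i\setminus\operatorname{Sing}Z_{i+1}$. All three properties now hold for $i+1$.

The dimensions decrease strictly, so the process ends at a point $z\in U_m$. Every $Z_i$ is smooth at $z$.

### Step 3. The basis elements may be changed modulo $I_i$

**Lemma 9.** *For each $i<m$, let $B_i$ be any basis of $V_i$. For each $f\in B_i$, choose any $\tilde f\in f+I_i$. Then $\prod_{i<m}\prod_{f\in B_i}(\tilde f)^{\lambda_i}$ is lc at $z$.*

*Proof.* Each $\tilde f$ is nonzero, since $f\notin I_i$. We prove by descending induction on $j=m,\dots,1$ that
$$\prod_{i<j}\mathfrak b_i(B_i)^{\lambda_i}\cdot\prod_{j\le i<m}\ \prod_{f\in B_i}(\tilde f)^{\lambda_i}\tag{6}$$
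is lc at $z$ for *all* choices of the bases and of the $\tilde f$. The case $j=m$ follows from (b$_m$). The case $j=1$ is the lemma, because $I_0=0$.

Let $1\le j<m$, and suppose that some product (6) is not lc at $z$. Let $v$ witness this. For each $i<j$, replace $B_i$ by a basis adapted to both $v$ and $v_j$. By (4), the value of $v$ on (6) does not decrease, so the new product is still not lc at $z$. By (4) and (c$_j$),
$$v_j\Big(\prod_{i<j}\mathfrak b_i(B_i)^{\lambda_i}\Big)=A(v_j).\tag{7}$$
Now apply Lemma 6 with $v'=v_j$ to each factor $(\tilde f)^{\lambda_j}$, $f\in B_j$, in turn. Each time, $\mathfrak c$ is the product of all the other factors, and $v_j(\mathfrak c)\ge A(v_j)$ by (7). Each application replaces $(\tilde f)$ by $(\tilde f)+I_j=(f)+I_j$, and the product stays non-lc at $z$.

We end with a product of the form (6) for $j+1$ that is not lc at $z$. This contradicts the induction hypothesis. ∎

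### Step 4. One valuation bounds the total degree

**Lemma 10.** $\displaystyle\sum_{i<m}\lambda_i\,\sigma_{r_i}(N_i)\le\sum_{j=1}^n\frac1{a_j}.$

*Proof.* The $Z_i$ are nested and smooth at $z$. So there are $y_1,\dots,y_n\in R$, forming local coordinates centred at $z$, such that for each $i$ the $y_j$ with $j>r_i$ lie in $I_i$ and generate it near $z$.

Let $w(f)$ be the least weight of a monomial in the Taylor series of $f$ in these coordinates. The weights $1/a_j$ are rational, so $w$ is a divisorial valuation, given by a weighted blow-up. Its centre is $z$, and $A(w)=\sum_j1/a_j$.

Fix $i<m$. Since $Z_i$ is irreducible and $V_i\cap I_i=0$, restriction to $Z_i$ embeds $V_i$ in $\mathbb C[[y_1,\dots,y_{r_i}]]$. Order the monomials by weight, breaking ties arbitrarily. Gaussian elimination gives a basis $B_i$ whose restrictions have distinct lowest monomials. For $f\in B_i$, let $q_f$ be the weight of the lowest monomial of $f|_{Z_i}$. Then
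$$\sum_{f\in B_i}q_f\ge\sigma_{r_i}(N_i).$$
In the full Taylor series of $f$, every term of weight less than $q_f$ involves some $y_j$ with $j>r_i$. There are finitely many such terms, and they all lie in $I_i$. Subtracting them gives $\tilde f\in f+I_i$ with $w(\tilde f)\ge q_f$.

By Lemma 9,
$$\sum_{i<m}\lambda_i\,\sigma_{r_i}(N_i)\le\sum_{i<m}\lambda_i\sum_{f\in B_i}w(\tilde f)\le A(w)=\sum_{j=1}^n\frac1{a_j}.\qquad∎$$

### Step 5. Conclusion

We now choose the bases afresh. For each $i<m$, let $B_i$ be adapted to both the degree and $v_m$. Put
$$\mathfrak a=\prod_{i<m}\mathfrak b_i(B_i)^{\lambda_i}.$$
By Lemmas 8 and 10, $\mathfrak a$ has degree at most $(1+\varepsilon)\sum_j1/a_j$. By (b$_m$), it is lc on $U_m$. By (4) and (c$_m$), we have $v_m(\mathfrak a)=A(v_m)$, and the centre of $v_m$ is $\{z\}$.

Let $\mathfrak m=(x_1-z_1,\dots,x_n-z_n)$. Choose a rational $\eta>0$ so small that $\mathfrak m^\eta$ has degree at most $\varepsilon$. Since $v_m(\mathfrak m)>0$, there is a rational $\theta\in(0,1)$ with
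$$\theta\,v_m(\mathfrak a)+\eta\,v_m(\mathfrak m)>A(v_m).$$
Thus $\mathfrak a^\theta\mathfrak m^\eta$ is not klt at $z$.

If the centre of $v$ contains a point of $U_m\setminus\{z\}$, then $v(\mathfrak m)=0$, and so
$$v(\mathfrak a^\theta\mathfrak m^\eta)\le\theta A(v)<A(v).$$
Hence $\mathfrak a^\theta\mathfrak m^\eta$ is klt on $U_m\setminus\{z\}$. Lemma 5 gives
$$\mu(K,\mathbb Z^n)\le(1+\varepsilon)\sum_{j=1}^n\frac1{a_j}+\varepsilon.$$
Letting $\varepsilon\to0$ proves Theorem 1. ∎

## References

- [AI] F. Ambro, A. Ito, *Successive minima of line bundles*, arXiv:1901.09341.
- [AS] U. Angehrn, Y.-T. Siu, *Effective freeness and point separation for adjoint bundles*, Invent. Math. 122 (1995).
- [AZ] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, Forum Math. Pi 10 (2022).
- [Bar] F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
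- [BLPS] W. Banaszczyk, A. Litvak, A. Pajor, S. Szarek, *The flatness theorem for nonsymmetric convex bodies via the local theory of Banach spaces*, Math. Oper. Res. 24 (1999).
- [Bom] E. Bombieri, *Algebraic values of meromorphic maps*, Invent. Math. 10 (1970).
- [Dad] D. Dadush, *Integer programming, lattice algorithms, and deterministic volume estimation*, Ph.D. thesis, Georgia Tech, 2012.
- [Dem] J.-P. Demailly, *Analytic Methods in Algebraic Geometry*, International Press, 2012.
- [FO] K. Fujita, Y. Odaka, *On the K-stability of Fano varieties and anticanonical divisors*, Tohoku Math. J. 70 (2018).
- [Han] J. Han, *A linear bound for Fujita's freeness conjecture*, arXiv:2609.01574.
- [Hel] S. Helmke, *On Fujita's conjecture*, Duke Math. J. 88 (1997).
- [Hen] M. Henk, *Free planes in lattice sphere packings*, arXiv preprint, August 2003.
- [JM] S.-Y. Jow, E. Miller, *Multiplier ideals of sums via cellular resolutions*, Math. Res. Lett. 15 (2008); arXiv:math/0703299.
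- [KL] R. Kannan, L. Lovász, *Covering minima and lattice-point-free convex bodies*, Ann. of Math. 128 (1988).
- [Kup] G. Kuperberg, *From the Mahler conjecture to Gauss linking integrals*, Geom. Funct. Anal. 18 (2008).
- [Laz] R. Lazarsfeld, *Positivity in Algebraic Geometry II*, Springer, 2004.
- [LRR] B. Letwin, V. Reis, T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.
- [Mal] A. V. Malyshev, *Estimates of the inhomogeneous arithmetical minimum of the product of linear forms*, Zap. Nauchn. Sem. LOMI 160 (1987).
- [MSW] L. Mayrhofer, J. Schade, S. Weltge, *Lattice-free simplices with lattice width $2d-o(d)$*, arXiv:2111.08483.
- [OAI1] OpenAI, *The symmetric Mahler conjecture and its equality cases*, preprint, September 2026, github.com/openai/math.
- [OAI2] OpenAI, *Fujita's freeness conjecture*, preprint, September 2026, github.com/openai/math.
- [RR] V. Reis, T. Rothvoss, *The subspace flatness conjecture and faster integer programming*, arXiv:2303.14605.
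- [RS] C. A. Rogers, G. C. Shephard, *The difference body of a convex body*, Arch. Math. 8 (1957).
- [Sol] O. N. Solan, *Intersections of diagonal orbits*, arXiv:1612.08765.
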